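# Binary Constraint Satisfaction Problems Defined by a Language and Excluded Topological Minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The complexity of the Constraint Satisfaction Problem (CSP) is understood when only the constraint language is restricted, and when only the constraint graph is restricted. We determine when a dichotomy survives the combination of the two, for every class of constraint graphs closed under topological minors. If the class has bounded treewidth then every language is tractable, and if it contains all graphs then the Bulatov–Zhuk dichotomy applies. For every other class, each problem in NP is polynomial-time equivalent to $H$-colouring on that class, for some fixed graph $H$. Unless P = NP, each such class therefore carries problems of intermediate complexity, and tractability on it is undecidable.

We also consider the other standard refinement of structure, which is to add positive edges to a forbidden pattern. We classify all finite sets of forbidden sub-patterns in which no two variables are joined by both a positive and a negative edge. Each defines a problem that is either NP-complete or solvable in quasi-polynomial time.

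## 1 Introduction

An instance of the binary CSP asks for values for a set of variables, subject to constraints on pairs of them. The problem is NP-complete, and there are two classical ways to make it easier. One may fix the *language* of allowed relations, and then the problem is either in P or NP-complete [2, 16, 27]. Or one may restrict the *structure* of the constraint graph, and then tractability is governed by treewidth [11, 15].

Restrictions that involve both aspects are called *hybrid*. Cohen, Cooper, Jeavons and Živný [4] proposed a common framework for them. In it, structure is described by patterns excluded as topological minors, and languages by augmented patterns. They hoped that this would lead to a systematic identification of tractable classes. The basic test for this programme is a class with one restriction of each kind: a fixed language, and a set of graphs excluded from the constraint graph as topological minors.

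Earlier work on such classes has concentrated on planar graphs and on bounded degree. There are planar dichotomies for Boolean languages [9, 19] and for conservative languages [12], and larger non-conservative languages are listed as an open problem in [12]. The existence of a dichotomy for planar $H$-colouring is raised in [8]. Galluccio, Hell and Nešetřil [13] found that degree bounds create unexpected tractable cases.

Our main result deals with all sets of excluded topological minors at once. For a class of graphs $\mathcal G$, let $\mathrm{CSP}(H,\mathcal G)$ be the problem of deciding whether a given $G\in\mathcal G$ has a homomorphism to the fixed graph $H$. Call a problem *equivalent* to a set $L$ if $L$ has a polynomial-time many-one reduction to it, and it can be solved in polynomial time with an oracle for $L$.

**Theorem 1.1.** *Let $\mathcal G$ be a class of graphs closed under topological minors.*

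- *(a) If $\mathcal G$ has bounded treewidth, then the binary CSP with constraint graphs in $\mathcal G$ is in P.*
- *(b) If $\mathcal G$ contains all graphs, then every finite language gives a problem that is in P or NP-complete.*
- *(c) Otherwise, for every $L\in\mathrm{NP}$ there is a graph $H$ such that $\mathrm{CSP}(H,\mathcal G)$ is equivalent to $L$. For fixed $\mathcal G$, the graph $H$ can be computed from a machine for $L$ and its time bound.*

Parts (a) and (b) are the known results quoted above. Part (c) shows that they are the only two cases in which a dichotomy is possible, unless P = NP.

The proof uses two ideas from earlier work. Feder and Vardi [10] showed that monotone local rules capture NP once they can test for inequality, by marking out a grid and running a machine on it. We use their marking scheme. Nešetřil and Ossona de Mendez [23], Kun and Nešetřil [20] and Madelaine [22] showed that on sparse classes local rules can be compiled into a single target graph.

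A CSP cannot test for inequality, so the task is to stop the grid from branching, in a class about which we know almost nothing. We take a minimal graph outside the class and attach all but one piece of it to the corner of the grid. Any branching, however far from that corner, then supplies the missing piece. A second difficulty is that many grids may be glued together at single vertices. We overcome this by storing information on paths instead of vertices.

Structure can also be refined by adding positive edges to a forbidden pattern. For forbidden sub-patterns, dichotomies are known for negative patterns [3] and for patterns with two constraints [5]. We extend the first of these to patterns of any size with positive edges between non-adjacent variables (Theorem 6.2). This is a short application of a deep algorithm of Gartland et al. [14].

The paper is organised as follows. Section 2 gives definitions and two lemmas on local rules. Section 3 constructs the grids, and Section 4 runs a machine on them. Section 5 passes from labelled graphs to ordinary graphs and completes the proof of Theorem 1.1. Section 6 treats positive edges, and Section 7 lists some open problems.

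## 2 Preliminaries

### 2.1 The CSP

An instance of the binary CSP has finitely many variables, a finite domain for each, and a set of *compatible* pairs of values for each two variables. A *solution* assigns pairwise compatible values to all the variables. The *constraint graph* joins two variables if some pair of their values is incompatible.

The problem $\mathrm{CSP}(H,\mathcal G)$ is the binary CSP whose only relation is the edge relation of $H$ and whose constraint graph lies in $\mathcal G$. Membership of $\mathcal G$ is promised. By [4, Section 4], the classes closed under topological minors are exactly those obtained by excluding patterns of the form $\mathrm{Patt}(F)$, for graphs $F$.

### 2.2 Graphs

Graphs are finite and simple, and *subcubic* means of maximum degree at most three. We use the following standard facts [7].

- A subcubic graph is a minor of $G$ if and only if it is a topological minor of $G$.
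- Every planar graph is a minor of all graphs of sufficiently large treewidth.
- The face boundaries of a 3-connected plane graph do not depend on the embedding, and they are induced cycles whose removal leaves the graph connected.

**Theorem 2.1 (Jung [18]).** *If $p_1,p_2,p_3,p_4$ are distinct vertices of a 4-connected non-planar graph, then there are disjoint paths from $p_1$ to $p_3$ and from $p_2$ to $p_4$.*

A graph has *tree-depth* at most $p$ if there is a rooted forest on its vertices, with at most $p$ levels, such that every edge joins a vertex to one of its ancestors.

**Theorem 2.2 (Nešetřil and Ossona de Mendez [24]).** *Let $p\ge 1$.*

- *(a) If $\mathcal G$ excludes some topological minor, then there is $N\ge p$ such that every $G\in\mathcal G$ has a proper colouring $\gamma:V(G)\to\{1,\dots,N\}$ in which any $p$ colours induce a subgraph of tree-depth at most $p$.*
- *(b) A graph of tree-depth at most $p$, with vertex labels from a fixed finite set, has a label-preserving homomorphism to a subgraph of bounded size.*

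*Both bounds are computable.*

### 2.3 Local rules

A *labelled graph* has a label from a fixed finite set on each vertex. Homomorphisms must preserve labels, and also colours when these are present.

A *local problem* consists of a finite set of colours and a finite set of connected, labelled, coloured graphs, called *obstructions*. A coloured graph is *valid* if no obstruction has a homomorphism to it. The problem is to decide whether a labelled graph has a valid colouring.

The next lemma is known [20, 22, 23]. We include a proof to show that it is effective.

**Lemma 2.3.** *Let $\mathcal G$ exclude some topological minor. From any local problem one can compute a labelled graph $K$ such that a labelled graph $G\in\mathcal G$ has a valid colouring if and only if $G\to K$.*

**Proof.** Let $p$ bound the number of vertices in an obstruction. Suppose $G\in\mathcal G$ is validly coloured, and take $\gamma$ from Theorem 2.2(a). For each $p$-set $S$ of values of $\gamma$, let $r_S$ map the subgraph induced by $\gamma^{-1}(S)$ to a subgraph of bounded size, preserving labels and colours.

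Identify vertices $v$ that have the same label, the same colour, the same $\gamma(v)$, and the same $r_S(v)$ for every $S\ni\gamma(v)$. The resulting graph has bounded size. Any $p$ of its vertices induce a subgraph that maps back to $G$, by a suitable $r_S$, so it is valid.

Let $K$ be the disjoint union of all valid coloured graphs up to this size, with the colours forgotten. Then $G\to K$. Conversely, the union is valid because obstructions are connected, so any homomorphism to $K$ pulls back a valid colouring. ∎

Colours are attached to vertices, and one vertex may belong to many unrelated parts of a graph. The next lemma lets us attach information to paths instead.

**Lemma 2.4.** *Let $\mathcal G$ exclude some topological minor, let $\Sigma$ be a finite set, and let $\ell=2^{k-1}$. There are a finite set $C$ and a function $\delta:C^\ell\to\Sigma$ with the following property. Let $\varphi$ map a family of $\ell$-vertex paths in some $G\in\mathcal G$ to $\Sigma$, taking equal values on any two paths that share at least $k$ vertices. Then there is $\chi:V(G)\to C$ such that $\varphi(\pi)=\delta(\chi(\pi))$ for every path $\pi$ in the family.*

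**Proof.** Take $\gamma$ from Theorem 2.2(a) with $p=\ell$. For each $\ell$-set $S$ of values, fix a forest witnessing the tree-depth of $\gamma^{-1}(S)$, and let $d_S(v)$ be the level of $v$ in it.

Given $\pi$, let $S$ be the first $\ell$-set containing its values. Every subpath of $\pi$ has a unique vertex of least level, and this vertex is an ancestor of all the others. Let $v_1$ be this vertex for $\pi$. Delete it, keep the longer remaining subpath (the first, in case of a tie), and repeat. After $i\le k-1$ deletions at least $\ell/2^i$ vertices remain. We therefore obtain vertices $v_1,\dots,v_k$, each an ancestor of the next.

The set $S$, and the positions and levels of the $v_i$, can be read from the values of $\gamma$ and the functions $d_S$ along $\pi$. Moreover, $v_k$, $S$ and the $k$ levels determine all of $v_1,\dots,v_k$, and so they determine $\varphi(\pi)$.

Let $\chi(v)$ record $\gamma(v)$, all the levels of $v$, and a table giving this value of $\varphi$ for each $S$ and each sequence of levels. The function $\delta$ locates $v_k$ and consults its table. ∎

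## 3 Grids that cannot branch

In Sections 3 to 5 we fix a class $\mathcal G$ as in Theorem 1.1(c). Since it has unbounded treewidth, it contains every planar subcubic graph. We distinguish two cases:

- **Case A:** $\mathcal G$ omits some subcubic graph.
- **Case B:** $\mathcal G$ contains all subcubic graphs.

### 3.1 Cells and boards

In each case we will specify the following data.

- A connected graph $Q$, the *cell*, with a distinguished path on $2^{k-1}$ vertices, its *spine*.
- Edges, called *links*, that join a cell to a second cell on its right or above it.
- A graph $\Phi$, the *anchor*, with edges to certain vertices of a cell, called *ports*. The anchor and this cell together form a connected graph.

A *row* is a word $a=a_0\cdots a_w$ of the form $\triangleright\,x\,\square^m\triangleleft$, where $x\in\{0,1\}^*$ and $m\ge1$.

**Construction 3.1.** For a row $a$ and $h\ge0$, the *board* $B(a,h)$ has a cell at each position $(i,j)$ with $0\le i\le w$ and $0\le j\le h$. Neighbouring cells are linked, and the anchor is attached to the cell $(0,0)$.

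The *type* of the cell $(i,j)$ records the symbol $a_i$, whether $j=0$, and the parities of $i$ and $j$. A type with $j=0$ is a *bottom* type. The vertex $q$ of a cell of type $\theta$ has label $(\theta,q)$, and each vertex of the anchor has a label of its own.

Consider four kinds of labelled subgraph of a board: one cell, two linked cells, a $2\times2$ array of linked cells, and the anchor with its cell. Their homomorphic images in a labelled graph $G$ are called *tiles*, *dominoes*, *blocks* and *seeds*, respectively. Within each of these subgraphs the labels are distinct, so the homomorphisms are injective. Also:

$(*)$ If two tiles, or two dominoes of the same direction, have the same parities, then any common vertex plays the same role in both.

**Definition 3.2.** The tiles that are *live for* a given seed form the least set with these properties:

- it contains the tile of the seed;
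- it contains both tiles of a domino whenever it contains one;
- it contains every tile whose spine shares at least $k$ vertices with the spine of a member.

A tile is *live* if it is live for some seed.

**Proposition 3.3.** *The data above, and a class $\mathcal G^+\supseteq\mathcal G$ that excludes a topological minor, can be chosen so that all boards lie in $\mathcal G^+$ and the following hold in every labelled graph $G\in\mathcal G^+$.*

- *(F1) If the spine of a tile shares at least $k$ vertices with the spine of a live tile, then the two spines are equal.*
- *(F2) If the left tiles of two horizontal dominoes are live and have the same spine, then their right tiles have the same spine. The same holds in the other three directions.*

We prove this separately in the two cases. Note that subdividing edges or adding edges never turns a graph outside $\mathcal G$ into a member of $\mathcal G$.

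### 3.2 Classes that omit a subcubic graph

Let $c+1$ be the least crossing number of a subcubic graph $F\notin\mathcal G$. Then $c\ge0$, and $\mathcal G$ contains every subcubic graph with crossing number at most $c$. Let $\mathcal G^+$ be the class of graphs with no $F$ minor. It contains $\mathcal G$, because $F$ is subcubic.

We may take $F$ to be connected, by drawing its components apart and joining them through subdivision vertices. After further subdivision, $F$ has a drawing with $c+1$ crossings in which two edges $f_1f_3$ and $f_2f_4$ cross each other and nothing else. Their ends are distinct and appear around the crossing in the order $f_1,f_2,f_3,f_4$. The anchor $\Phi$ is $F$ without these two edges.

Put $k=17$. The cell consists of $2^{12}$ concentric cycles of length 16, where vertex $i$ of each cycle is adjacent to vertices $i$ and $i+1$ of the next. This is a 4-connected plane graph with faces of length at most 16. Its spine is a Hamiltonian path.

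Divide the outer cycle into four sides of four vertices each. Links match the facing sides of neighbouring cells in planar order. The ports are the vertices $p_1,\dots,p_4$ of the left side, in order, and $p_i$ is joined to $f_i$.

Every board can be drawn with $c$ crossings, by placing the cells in a small disc around the removed crossing. Replacing each vertex by a path gives a subcubic graph with $c$ crossings that has the board as a minor. This graph lies in $\mathcal G$, so the board lies in $\mathcal G^+$.

**Proof of (F1) and (F2) in Case A.** Fix a seed in $G\in\mathcal G^+$. Let $U$ be the union of the tiles that are live for it and the dominoes that they form.

Tiles and dominoes are 4-connected, and a union of two 4-connected graphs with four common vertices is 4-connected. Hence $U$ is 4-connected. It contains the ports of the seed, and its labels show that it is disjoint from the anchor. If $U$ were non-planar, Theorem 2.1 would give two paths that complete the anchor to a subdivision of $F$. So $U$ is planar.

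Let $R$ be a cell or a pair of linked cells. Let $\tau,\tau'$ be two copies of $R$ in $U$ with the same parities, and let $A$ be the set of vertices of $R$ on which they agree. We claim that if $A\ne V(R)$, then $A$ lies on one face of $R$.

Let $D$ be a component of $R-A$. By $(*)$, the connected set $\tau'(D)$ is disjoint from $\tau(R)$. In a plane embedding of $U$ it therefore lies inside one face of $\tau(R)$. So the neighbourhood $N(D)$ lies on one face boundary of $R$.

This boundary is an induced non-separating cycle, and each of its vertices has a neighbour off it. Thus $R-N(D)$ is connected, and so it equals $D$. Hence $A=N(D)$, which proves the claim.

A face of a cell has at most 16 vertices, which gives (F1). Tiles with the same spine are equal, and a face of a linked pair has fewer vertices than a cell, which gives (F2). ∎

### 3.3 Classes that contain all subcubic graphs

Let $\Delta\ge3$ be the largest integer such that $\mathcal G$ contains all graphs of maximum degree $\Delta$. Choose $F\notin\mathcal G$ of maximum degree $\Delta+1$, with as few vertices of that degree as possible. As before, we may take $F$ to be connected.

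Delete one vertex of degree $\Delta+1$ from $F$ to obtain $\Phi$, and let $f_1,\dots,f_{\Delta+1}$ be its former neighbours. Put $\mathcal G^+=\mathcal G$ and $k=\Delta+1$.

The cell is built in two steps.

1. **The tree.** Start with the spine $s_1,\dots,s_\ell$, where $\ell=2^{k-1}$. Attach new vertices, the left, right, lower and upper *arms*, to $s_1,s_2,s_3,s_4$ respectively. Add leaves until each spine vertex has degree $\Delta$ and each arm has degree $\Delta-1$. There are then $m>\Delta$ leaves.

2. **The support.** Take a subcubic graph partitioned into $m$ connected *branch sets*, any two of which are joined by an edge. Each branch set is to contain six vertices of degree one, called *terminals*. Identify one terminal of each branch set with a leaf of the tree, using each leaf once.

Links join the facing arms of neighbouring cells. Four further terminals of each branch set carry links to the corresponding branch sets of the four neighbouring cells. The sixth terminals of $\Delta+1$ branch sets are the ports $p_1,\dots,p_{\Delta+1}$, and $p_i$ is joined to $f_i$.

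Finally, subdivide each edge of the support, each edge of $\Phi$, and each edge $f_ip_i$ at least 20 times. The new vertices join an adjacent branch set or the anchor, as appropriate. Facing arms already lie in opposite colour classes of the tree, so we can choose the parities of these subdivisions to make every board bipartite.

A board has maximum degree at most $\Delta+1$, and it has fewer vertices of degree $\Delta+1$ than $F$ does. So it lies in $\mathcal G$.

**Proof of (F1) and (F2) in Case B.** Fix a seed in $G\in\mathcal G$. Let $P$ be its set of ports, and let $G_0$ be $G$ without its anchor. In this proof "live" refers to this seed.

Let $u$ be a spine vertex or an arm of a tile. There cannot be $\Delta+1$ paths from $u$ to $P$ in $G_0$ that share only $u$, since they would complete a subdivision of $F$. By Menger's theorem, some set $S_u\not\ni u$ of at most $\Delta$ vertices meets every path from $u$ to $P$ in $G_0$.

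*Claim. If $|S|\le\Delta$, then every branch set of a live tile that avoids $S$ is joined to $P$ in $G_0-S$.*

The branch sets of a tile are pairwise adjacent, so it is enough to find one such set in each live tile. We follow Definition 3.2.

- In the tile of the seed, $\Delta+1$ branch sets contain ports, and one of them avoids $S$.
- A domino has $m$ disjoint linked pairs of branch sets, and one pair avoids $S$.
- Suppose two tiles share $\Delta+1$ spine vertices. From each spine vertex there is a path to a leaf that uses no other spine vertex. For each shared vertex, take this path and the branch set of its leaf, in both tiles. This gives $\Delta+1$ connected sets, which are disjoint because their labels are. One of them avoids $S$, and it joins branch sets of the two tiles.

This proves the claim.

Now let $R$ be a cell or a pair of linked cells. Let $T$ be its tree, which for a pair consists of both trees and the link between their arms. Let $\tau$ be a copy of $R$ made of live tiles, and let $u$ have degree $\Delta$ in $T$.

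A *sector* at $u$ is a component of $T-u$, together with the branch sets of the leaves of $T$ that it contains. There are $\Delta$ sectors, and they are disjoint. By the claim, $S_{\tau(u)}$ meets the image of each. So it has exactly one vertex in each image, and $S_{\tau(u)}\subseteq\tau(R)$.

Suppose a neighbour $v$ of $u$ also has degree $\Delta$ in $T$. Its sector contains two paths from $v$ to different branch sets, sharing only $v$. A single vertex must block both, so $\tau(v)\in S_{\tau(u)}$.

Let $\tau'$ be a second such copy, with the same parities and with $\tau'(u)=\tau(u)$. The same argument gives $\tau'(v)\in S_{\tau(u)}\subseteq\tau(R)$. By $(*)$, we have $\tau'(v)=\tau(v)$.

The vertices of degree $\Delta$ in $T$ form a connected set that contains every spine of $R$. So two copies that agree on one spine vertex agree on all of them. This gives (F1) and (F2). ∎

**Example 3.4.** For planar graphs we may take $F$ to be a subdivision of $K_{3,3}$, and for graphs of maximum degree $\Delta$ we may take $F=K_{1,\Delta+1}$. In these classes the anchor plays a minor part. It is essential for classes such as the $K_t$-minor-free graphs with $t$ large, in which a grid without an anchor can branch along a whole line.

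## 4 Computing on a board

Let $L\subseteq\{0,1\}^*$ be in NP. By the standard oblivious simulation, $L$ is accepted by a nondeterministic one-tape machine $M$ with the following properties.

- The tape initially holds $\triangleright x\square\square\cdots$. The head starts on $\triangleright$ and never moves to its left.
- The position of the head depends only on the time and on $|x|$.
- Every computation first enters the accepting or the rejecting state at time $p(|x|)$, where $p$ is polynomially bounded and computable in polynomial time. The head then moves right for ever, without a change of state.

We run $M$ on rows, with the convention that the configuration freezes when the head reaches $\triangleleft$. Call $(a,h)$ *bad* if, in every computation on the row $a$, the head is on $\triangleleft$ in the rejecting state at time $h$.

The time $t$ at which the head first reaches $\triangleleft$ is the same for all computations, and can be found in polynomial time. If $a$ contains the input $x$, then

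$$(a,h)\text{ is bad}\iff p(|x|)\le t\le h\ \text{ and }\ x\notin L. \tag{1}$$

Let $B_x=B(a,h)$, where $a=a_0\cdots a_w$ contains $x$ and $p(|x|)+1$ blanks, and $h=p(|x|)+w$. This pair $(a,h)$ is bad exactly when $x\notin L$.

We encode computations in the usual way. A *window* lists the contents of three consecutive tape squares, with a dummy symbol beyond each end of the tape. The content of the scanned square includes the state and the next transition. Two windows are *horizontally compatible* if they overlap consistently. They are *vertically compatible* if the middle entry of the second can result from the first in one step.

A window is *allowed* for a type if the following hold.

- It has dummy symbols exactly to the left of $\triangleright$ and to the right of $\triangleleft$, as determined by the symbol of the type.
- For a bottom type, its middle entry is the symbol of the type. This entry is scanned if and only if it is $\triangleright$, and then the state is initial.
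- For a type with symbol $\triangleleft$, its middle entry is not scanned in the rejecting state.

The positions of $B(a,h)$ can be filled with allowed, compatible windows if and only if $(a,h)$ is not bad.

**Proposition 4.1.** *There is a labelled graph $K$ such that $B_x\to K$ if and only if $x\in L$. Moreover, for labelled graphs $G\in\mathcal G^+$, one can decide whether $G\to K$ in polynomial time with an oracle for $L$.*

**Proof.** Apply Lemma 2.4 to $\mathcal G^+$, where $\Sigma$ consists of the windows and one further symbol, *idle*. In a graph coloured by $C$, the *state* of a tile is the value of $\delta$ on its spine. A tile is *busy* if its state is a window. Consider these rules.

- **(R1)** The tile of a seed is busy.
- **(R2)** In a horizontal domino of bottom types, if the left tile is busy then so is the right. In a vertical domino with symbol $\triangleright$, if the lower tile is busy then so is the upper.
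- **(R3)** In a block, if the other three tiles are busy then so is the upper right tile.
- **(R4)** The window of a busy tile is allowed for its type. Two busy tiles that form a domino have compatible windows.

These rules define a local problem. Let $K$ be the graph given by Lemma 2.3. We now determine when $G\in\mathcal G^+$ has a valid colouring.

A *site* is the spine of a live tile. By (F2), dominoes define partial maps $E,W,N,S$ on sites, giving the neighbour to the right, to the left, above and below. The maps $E$ and $W$ are mutually inverse, and so are $N$ and $S$.

Call a site *active* if rules (R1)–(R3) force it to be busy. An *origin* is the site of a seed. For an origin $o$, write $o(i,j)=N^jE^i(o)$ when this is defined. Such a site determines $o$, $i$ and $j$: apply $S$ until a bottom type is reached, and then apply $W$ until the symbol is $\triangleright$.

*Claim. Every active site has the form $o(i,j)$. For all $i'\le i$ and $j'\le j$ the site $o(i',j')$ exists and is active, and $E(o(i',j'))=o(i'+1,j')$ when $i'<i$.*

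We use induction on the derivation of activity. The cases (R1) and (R2) are immediate. For (R3), let the lower left site of the block be $o(i,j)$. The upper left site is then $o(i,j+1)$.

The lower right site is active, so it is some $o'(i',j')$, and $i'\ge1$ because its symbol is not $\triangleright$. By induction its left neighbour is $o'(i'-1,j')$. This neighbour is also $o(i,j)$, so the lower right site is $o(i+1,j)$.

The upper right site is therefore $o(i+1,j+1)$, and it equals $E(o(i,j+1))$. The remaining assertions follow from those for $o(i,j+1)$ and $o(i+1,j)$. This proves the claim.

So the active sites fall into disjoint *regions*, one for each origin. Each region is identified with a finite subset of $\mathbb N^2$ that is closed under decreasing either coordinate. Two active sites form a domino exactly when they are neighbours in the same region. The symbols along the bottom of a region form a prefix of a row, and symbols are constant on columns.

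A valid colouring fills each region with allowed, compatible windows. Conversely, suppose each region has such a filling, and give every other spine the state idle. By (F1), two spines that share $k$ vertices are either equal or both idle. Lemma 2.4 then gives a colouring with these states, and it satisfies (R1)–(R4).

It remains to decide whether a region can be filled.

- If it has no column with symbol $\triangleleft$, it can. Complete its bottom symbols to a row, and restrict any computation on that row to the region.
- Otherwise its bottom symbols form a row $a$, and its last column reaches some height $h$. The region contains the whole rectangle of $B(a,h)$, so it cannot be filled if $(a,h)$ is bad. If $(a,h)$ is not bad, continue a computation witnessing this beyond time $h$, and restrict it to the region.

Tiles, dominoes, blocks and seeds have bounded size, so the regions can be found in polynomial time. By (1), each needs at most one oracle query.

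Finally, $B_x\in\mathcal G^+$. Its tiles are exactly its cells, and they form a single region. So $B_x\to K$ if and only if $x\in L$. ∎

## 5 Removing the labels

We now encode the labels in the graph itself, without leaving $\mathcal G$.

**Definition 5.1.** A graph is *spacious* if it is bipartite, has girth greater than 10, and each vertex lies on a path of length between 1 and 5 whose ends have degree at most two.

In Case B every board is spacious. A cycle either uses a subdivided edge or passes from arm to arm through at least four cells, so it has length at least 16. Each spine vertex or arm lies on a path of length at most five between two leaves. Every other vertex lies on or at the end of a subdivided edge. We put $B'_x=B_x$.

In Case A, start from the drawing of $B_x$ with $c$ crossings. Replace each vertex by a path with one vertex for each incident edge, in cyclic order. Then replace every edge by a path of length 20. Give each new vertex the label of the vertex it replaces, or of the nearer end of its edge, breaking ties arbitrarily.

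The resulting graph $B'_x$ is subcubic and spacious, and is drawn with $c$ crossings. Contracting all edges whose ends have equal labels recovers $B_x$.

The next lemma uses subdivisions of $K_4$ whose four faces have the same odd length. Their rigidity is known; see for example [1].

**Lemma 5.2.** *Fix a set of labels and a degree bound. There is a finite set of connected rooted graphs, called detectors, each associated with a label, with the following property. From a spacious labelled graph $B$ within the degree bound one can construct in polynomial time an unlabelled graph $\hat B$ such that:*

- *(a) $\hat B$ is obtained by attaching a planar graph, by a single edge, to each vertex of degree at most two, and all new vertices have degree at most three;*
- *(b) some detector for $\lambda$ has a homomorphism to $\hat B$ sending its root to $v$ if and only if $v$ is a vertex of $B$ with label $\lambda$.*

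**Proof.** Greedily give the vertices of $B$ identifiers from a bounded set, so that vertices within distance 10 have different identifiers. The *view* of a vertex is the isomorphism type of the ball of radius five around it, with its centre, labels and identifiers. There are boundedly many possible views.

Fix a large odd number $g$. A *tag* is obtained from $K_4$ by replacing its three pairs of opposite edges with paths of lengths $r_1,r_2,r_3$, where $r_1+r_2+r_3=g$. It has $2g-2$ vertices and $2g$ edges, and its odd cycles have length $g$.

Choose pairwise non-isomorphic tags $T_\alpha$, one for each view $\alpha$, and fix a vertex of degree two in each. To form $\hat B$, join each vertex of degree at most two to this vertex in a new copy of the tag for its view.

Any two vertices of a tag are joined by an odd path of length less than $g$. This is clear if they lie on a common cycle of length $g$. Otherwise they are interior to opposite paths, say those of length $r_1$, and they lie on cycles of lengths $2(r_1+r_2)$ and $2(r_1+r_3)$. On each of these cycles the two arcs between the vertices have equal parity. The parities for the two cycles differ, because $g$ is odd. Take the shorter arc on the cycle where they are odd.

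The graph $\hat B$ has no odd cycle shorter than $g$, so every homomorphism from a tag to $\hat B$ is injective. Its image is 2-connected and not bipartite, so it lies in one attached tag. Counting vertices and edges shows that $T_\alpha$ can only map onto a copy of $T_\alpha$.

Now take a view $\alpha$, a path $v_0\cdots v_r$ from its centre with $1\le r\le5$, and a view $\beta$ whose centre has the identifier of $v_r$. Join the fixed vertices of $T_\alpha$ and $T_\beta$ by a path whose interior is $v_0\cdots v_r$. For each $i$, this graph rooted at $v_i$ is a detector for the label of $v_i$. Since $B$ is spacious, each of its vertices is found by a detector for its own label.

Conversely, suppose this detector maps to $\hat B$. Its tags map onto tags attached at distinct vertices $w$ and $w'$, with views $\alpha$ and $\beta$ and at distance at most $r$. Only one vertex in the ball around $w$ has the identifier of $v_r$, so $w'$ is that vertex. By the girth condition, the path corresponding to $v_0\cdots v_r$ is the unique shortest path from $w$ to $w'$. The detector must follow it, so its root maps to a vertex with the correct label. ∎

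**Proof of Theorem 1.1(c).** Take $K$ from Proposition 4.1. Define a local problem on unlabelled graphs, with colours $V(K)\cup\{*\}$ and two rules.

- The root of a detector for $\lambda$ must be coloured by a vertex of $K$ with label $\lambda$.
- If adjacent vertices are both coloured by vertices of $K$, then their colours must be adjacent in $K$. In Case A there is one exception: if the two colours have the same label, then they must instead be equal.

By Lemma 2.3 there is a graph $H$ such that $G\in\mathcal G$ has a valid colouring if and only if $G\to H$.

Given $G\in\mathcal G$, use the detectors to assign labels to its vertices. If some vertex receives two labels, then $G\not\to H$. Otherwise let $G'$ be the subgraph induced by the labelled vertices. In Case A, also contract all edges whose ends have equal labels.

In both cases $G'\in\mathcal G^+$. The unlabelled vertices can be coloured $*$, so $G\to H$ if and only if $G'\to K$. By Proposition 4.1 this can be decided in polynomial time with an oracle for $L$.

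For the other direction, map $x$ to the graph $G$ obtained by applying Lemma 5.2 to $B'_x$. In Case A, $G$ is subcubic and has crossing number at most $c$. In Case B, it has maximum degree at most $\Delta+1$ and fewer vertices of that degree than $F$. So $G\in\mathcal G$. By Lemma 5.2(b) we have $G'=B_x$, and hence $G\to H$ if and only if $x\in L$.

Once $\mathcal G$ is fixed, every step in the construction of $H$ is effective. ∎

**Corollary 5.3.** *Let $\mathcal G$ be as in Theorem 1.1(c), and assume that* $\mathrm P\ne\mathrm{NP}$. *Then there is a graph $H$ for which $\mathrm{CSP}(H,\mathcal G)$ is neither in P nor NP-hard. Moreover, it is undecidable whether $\mathrm{CSP}(H,\mathcal G)$ is in P for a given $H$.*

**Proof.** By Ladner's theorem [21], some $L\in\mathrm{NP}\setminus\mathrm P$ is not NP-hard even under Turing reductions. This gives the first statement.

For the second, given a Turing machine, let $L$ be the set of satisfiable formulas $\psi$ such that the machine halts within $|\psi|$ steps. Then $L$ is NP-complete if the machine halts, and empty otherwise. The corresponding graph $H$ can be computed from the machine. ∎

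## 6 Patterns with positive edges

We now leave the language unrestricted and forbid sub-patterns instead.

A *pattern* [4] is a finite set of points divided into *parts*, with *positive* and *negative* edges between points in different parts. It *occurs* in an instance if its parts can be sent to distinct variables, and its points to values of those variables, so that positive edges become compatible pairs and negative edges become incompatible pairs.

The graph $G_P$ of a pattern $P$ joins two parts if there is a negative edge between them. A *hinge* is a two-edge path in $G_P$ such that one point of the middle part has negative edges to both end parts.

**Definition 6.1.** A pattern is *unmixed* if no two parts are joined by both a positive and a negative edge. It is *pivotal* if each component of $G_P$ satisfies these conditions:

- it is a path or a subdivided claw;
- it contains at most one hinge;
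- if it has both a hinge and a vertex of degree three, then that vertex is the middle of the hinge.

All negative patterns are unmixed. So is the triangle with one positive and two negative edges that underlies the joint-winner property [6].

**Theorem 6.2.** *Let $\mathcal S$ be a finite set of unmixed patterns, and consider the binary CSP restricted to instances in which no member of $\mathcal S$ occurs. If some member is pivotal, then this problem can be solved in quasi-polynomial time. Otherwise it is NP-complete.*

The algorithm views solutions as independent sets, as in [17, 25]. It relies on the theorem of Gartland, Lokshtanov, Masařík, Pilipczuk, Pilipczuk and Rzążewski [14]: if each component of a fixed graph $J$ is a path or a subdivided claw, then a maximum independent set can be found in quasi-polynomial time in graphs with no induced copy of $J$. The hardness construction follows [3].

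**Proof.** Let $p\ge1$ bound the number of parts in a member of $\mathcal S$.

Suppose $P\in\mathcal S$ is pivotal. Form a graph on the variable–value pairs of an instance, joining two pairs if they are incompatible or have the same variable. Solutions are the independent sets whose size is the number of variables. Let $J$ consist of $p$ disjoint claws with legs of length $2p+1$. It suffices to show that an induced copy of $J$ yields an occurrence of $P$.

Each variable contributes to such a copy at most one vertex or one edge. Contract these edges. We obtain $p$ subdivided claws on the variables, with legs of length at least $p$, in which each edge comes from an incompatible pair. At the centre of each claw, at least two of the three edges come from the same value.

Embed each component of $G_P$ as an induced subgraph of its own claw. Send a vertex of degree three, or the middle of a hinge, to the centre. Send the two edges of a hinge along two edges that come from the same value.

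Map each point with a negative edge to the value at its end of the corresponding edge of $J$. This is well defined, because only points in the middle of a hinge have negative edges to two parts. Map every other point to any value of its variable that lies in $J$.

Negative edges now become incompatible pairs. Since $P$ is unmixed, positive edges join parts that are not adjacent in $G_P$. Their images are not adjacent in $J$, and hence are compatible. So $P$ occurs.

Now suppose that no member of $\mathcal S$ is pivotal. Satisfiability is NP-complete for formulas with clauses of size at most three, in which each variable occurs at most three times and each literal at most twice [26]. Given such a formula, keep its Boolean variables, and add a variable for each clause whose values are its literals.

For each occurrence of a literal in a clause, add Boolean variables $y_1,\dots,y_p$ and forbid exactly these pairs:

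- that literal, as the value of the clause, with $y_1=0$;
- $y_i=1$ with $y_{i+1}=0$, for $1\le i<p$;
- $y_p=1$ with the truth value that falsifies the literal.

The instance has a solution if and only if the formula does. Its constraint graph is subcubic and has girth greater than $p$. The variables other than the $y_i$ are at distance greater than $p$ from one another. Only these variables can have degree three or be the middle of a hinge, and each is the middle of at most one hinge.

Every pattern with at most $p$ parts that occurs in this instance is therefore pivotal. So no member of $\mathcal S$ occurs. ∎

## 7 Conclusions and open problems

Excluded topological minors and fixed languages each have a clean theory, but their combination is as varied as NP itself, apart from the two extreme cases. Unless P = NP, no effective criterion can identify all tractable classes in a framework that allows both. Positive edges behave better, at least between non-adjacent variables, where they leave the boundary found in [3] in place up to quasi-polynomial time.

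Several questions remain. The graphs $H$ that we construct are very large, and dichotomies do hold on planar graphs for Boolean and for conservative languages. It would be interesting to know whether Theorem 1.1(c) remains true when the language must contain all constants, and how small the domain can be.

Theorem 6.2 gives quasi-polynomial algorithms, and we have not shown that they can be made polynomial. A polynomial-time version of the algorithm in [14] would be enough. The classification of a single forbidden sub-pattern in which positive and negative edges join the same two parts also remains open.
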